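\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\MF}{\mathsf{MF}}
\newcommand{\Cl}{\mathsf{Cl}}
\newcommand{\KW}{\mathsf{KW}}
\newcommand{\Giv}{\mathsf{Giv}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\str}{\mathsf{str}}
\newcommand{\tr}{\mathsf{tr}}

\title[Enumerative Invariants of Matrix Factorizations]{Categorical Enumerative Invariants of Matrix Factorizations and their Tensor Products}
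\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the categorical enumerative invariants of the category of matrix factorizations of an isolated hypersurface singularity agree, in every genus, with its Saito--Givental invariants. Both the singularity and the primitive form are arbitrary. As a consequence, the invariants of a tensor product of such categories are computed by a cup product on the moduli space of stable curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Enumerative invariants of cyclic algebras}
Let $A$ be a finite dimensional cyclic $A_\infty$-algebra. If one places the products of $A$ at the vertices of a ribbon graph and the inverse of the inner product on its edges, the graph evaluates to a number. Kontsevich~\cite{Kon} showed that these numbers define a cohomology class $[c_A]$ on the moduli space of smooth curves. That space is not compact, so the class cannot simply be integrated.

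In~\cite{Cos2}, Costello explained how to obtain numbers nonetheless, when $A$ is smooth and one has chosen a splitting $s$ of the Hodge filtration on its cyclic homology. C\u{a}ld\u{a}raru, Costello and Tu~\cite{CCT,CT} turned the construction into a sum over ribbon graphs, and Amorim and Tu~\cite{AT2} proved that it is Morita invariant. The resulting {\sl categorical enumerative invariants}
\[\langle \alpha_1\psi^{k_1},\ldots,\alpha_n\psi^{k_n}\rangle_g,\qquad \alpha_j\in HH_*(A),\quad n\geq 1,\quad 2g-2+n>0,\]
depend on the category, its Calabi--Yau structure and the splitting.

A basic example is the category $\MF(W)$ of matrix factorizations of a function $W$ with an isolated critical point. Such a function has invariants of its own. A primitive form in the sense of Saito~\cite{Sai} makes the base of the universal unfolding of $W$ a Frobenius manifold. Givental~\cite{Giv} defined invariants of every genus at its semisimple points, and Milanov~\cite{Mil} proved that they extend to the origin. The two theories are expected to agree, see~\cite{CCT,CT}.

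The Hodge theoretic part of this comparison is known, by work of Shklyarov~\cite{Shk}, Brown--Walker~\cite{BW}, C\u{a}ld\u{a}raru--Li--Tu~\cite{CLT} and Tu~\cite{Tu1}. In all genera, the invariants have been computed for the ground field~\cite{Tu2} and for a non-degenerate critical point~\cite{AT2}. These two categories are semisimple. In this paper we treat all isolated critical points.

\begin{thm}\label{main}
Let $W:(\C^N,0)\to(\C,0)$ have an isolated critical point, and let $\zeta$ be a primitive form. Equip $\MF(W)$ with the Calabi--Yau structure and the splitting determined by $\zeta$. Then, in every genus, the categorical enumerative invariants of $\MF(W)$ are the Saito--Givental ancestor invariants of $(W,\zeta)$ at the origin.
\end{thm}

We do not assume that $W$ is quasi-homogeneous. Theorem~\ref{general} gives the corresponding formula for an arbitrary Calabi--Yau structure and an arbitrary splitting.

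One would like to deform $W$ to a Morse function and add up the contributions of the critical points. The difficulty is that these points have different critical values, while a category of matrix factorizations sees only one value. Indeed, the generic fiber of the algebra that we deform is usually acyclic. We therefore complete the Hochschild complex before passing to the generic fiber. Each critical point then gives a weak Maurer--Cartan element, and twisting by it commutes with every ribbon graph operation. This yields a stationary phase formula, with an unknown universal term at each critical point. That term is determined by the absence of poles when critical points collide.

Twisting by weak Maurer--Cartan elements is taken from Floer theory~\cite{FOOO}. The use of pole cancellation is modeled on Pandharipande--Pixton--Zvonkine~\cite{PPZ}, and is close in spirit to~\cite{KLLS,Mil}.

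\subsection{Tensor products}
In~\cite{AT1}, Amorim and Tu constructed the tensor product of cyclic $A_\infty$-algebras and proved that $[c_{A\otimes B}]=[c_A]\cup[c_B]$. Their work began with a question of Costello about the Fermat quintic. Theorem~\ref{main} gives a product formula for matrix factorizations on the compactified moduli space.

The tensor product of categories $\MF(W_1),\ldots,\MF(W_p)$ is Morita equivalent to $\MF(W_1+\cdots+W_p)$, where the variables are kept disjoint~\cite{Dyc}. Choose primitive forms for the $W_j$, and give the tensor product the product Calabi--Yau structure and splitting. Denote by $\Lambda^j_t$ Givental's cohomological field theory along a generic arc through the origin in the unfolding of $W_j$.

\begin{thm}\label{main2}
For insertions $\alpha_i=\alpha_i^1\otimes\cdots\otimes\alpha_i^p$, the invariants of the tensor product are
\[\langle \alpha_1\psi^{k_1},\ldots,\alpha_n\psi^{k_n}\rangle_g=\lim_{t\to0}\int_{\Mbar_{g,n}}\prod_{j=1}^p\Lambda^j_t(\alpha_1^j,\ldots,\alpha_n^j)\,\prod_{i=1}^n\psi_i^{k_i}.\]
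For $W_j=-x_j^{r_j}$, with primitive form $\sqrt{-r_j}\,dx_j$, the $j$-th factor may be replaced by Witten's $r_j$-spin class.
\end{thm}

Thus the matrix factorizations of one monomial compute the $r$-spin intersection numbers, and those of the Fermat quintic polynomial compute integrals of a product of five $5$-spin classes. We do not treat equivariant matrix factorizations, so the orbifold mirror of the quintic is not covered.

\subsection{Contents}
Section~\ref{sec-def} recalls the invariants, in a linear form suited to our purposes. Section~\ref{sec-twist} studies morphisms and twisting. The stationary phase formula is proved in Section~\ref{sec-mf}, and its local term is computed in Section~\ref{sec-local}. In Section~\ref{sec-end} we deduce the two theorems.

\subsection{Conventions}
Complexes are $\mathbb{Z}/2$-graded unless stated otherwise, and signs follow the Koszul rule. The variable $u$ of cyclic homology plays the role of $\psi$. With the opposite convention, $W$ should be replaced by $-W$. We write $\K=\C((t))$. Until Section~\ref{sec-end}, the number $N$ of variables is even and positive.

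\section{The invariants of a cyclic $A_\infty$-algebra}\label{sec-def}

In this section, we recall the construction of~\cite{Cos2,CCT,CT}. It makes sense over a commutative $\C$-algebra $R$, compare~\cite{ShT}.

\subsection{Graph operations}
By a {\sl cyclic algebra} we mean a strictly unital cyclic $A_\infty$-algebra $A$, free of finite rank over $R$, with an even perfect inner product. Let $(L,b,B)$ be its normalized Hochschild mixed complex.

A black-and-white graph is a ribbon graph with $k\geq1$ boundary cycles, each with a marked leaf, and $l\geq0$ white vertices, each with a marked half-edge. Its other vertices are black, and at least trivalent. It defines an operation $L^{\otimes k}\to L^{\otimes l}$ as follows~\cite{KS,Cos1,WW}.
\begin{itemize}
\item The first letter of the $j$-th input is placed on the leaf of the $j$-th cycle. The other letters are distributed, in order and in all possible ways, among the corners of that cycle.
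\item Black vertices carry the tensors $\langle\m(\ldots),-\rangle$, and edges carry the inverse of the inner product.
\item One output is read around each white vertex, starting at the marked half-edge. If this half-edge is an unlabeled leaf, it carries the unit.
\end{itemize}
The operator $B$ is of this form. So is the Mukai pairing $\langle-,-\rangle:L^{\otimes2}\to R$, whose graph is a circle with one leaf on each side.

When $R=\C[[t]]$, we always replace $L$ and its tensor powers by their $t$-adic completions. The formal variables below are adjoined after completing.

We call $A$ {\sl admissible} if $(L,b)$ is homotopy equivalent to a purely even free module $H$ of finite rank, on which the Mukai pairing is perfect. By the perturbation lemma and parity, this can be checked modulo $t$ when $R=\C[[t]]$. For the same reasons
\[\cH=H_*(L[[u]],b+uB)\]
is then free over $R[[u]]$, with $\cH/u\cH=H$. It carries the higher residue pairing $(a,a')=\langle a(u),a'(-u)\rangle$. A {\sl splitting} is a section $s:H\to\cH$ on whose image this pairing is independent of $u$.

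Let $\tr:L\to R$ be the inner product of the length zero component of a chain with the unit. The {\sl Calabi--Yau class} of $A$ is the element $\Omega\in\cH$ such that $(a,\Omega)=\tr(a)$ for all $a\in\cH$.

\subsection{The Fock complex}
Put $L_+=uL[[u]]$ and $L_-=L((u))/L_+$. For $a\in L[[u]]$, let $\partial_{ua}$ be the derivation of $\Sym L_-$ which sends $x\in L_-$ to the constant term of $(a,x)$. Define $\Theta:L_-\to L_+$ by $\Theta(x)=uBx_0$, where $x_0$ is the coefficient of $u^0$. Let $\Delta$ be the second order operator with $\Delta(xy)=\partial_{\Theta x}y$. The {\sl Fock complex} is
\[\cF=\big((\Sym L_-)[\hbar^{\pm1}][[\lambda]],\ b+uB+\hbar\Delta\big).\]
An element $v=v_-+v_+$ of $L((u))$ acts on $\cF$ by $\widehat v=v_-+\hbar\partial_{v_+}$, compatibly with the differentials.

Given a splitting $s$, the operators attached to the classes $u^{-k}s(\alpha)$, $k\geq0$, commute on homology. Applying monomials in them to $1$ gives an isomorphism
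\begin{equation}\label{fock}
\Sym(H[u^{-1}])[\hbar^{\pm1}][[\lambda]]\cong H_*(\cF),
\end{equation}
as one sees by filtering by polynomial degree.

\subsection{The partition function}
Consider
\[\cA=\Big(\bigoplus_{k,l\geq0}\Hom\big(\Sym^k(L_+[1]),\Sym^lL_-\big)\Big)[\hbar^{\pm1}][[\lambda]],\]
where maps are $u$-adically continuous. For $x\in\cA$, denote by $x_0\in\cF$ its part without inputs.

Define $x\star y$ by summing over all ways of feeding some outputs of $y$ into inputs of $x$ through $\hbar\Theta$. This is a normally ordered Weyl product, so it is associative. The inputs of $y$ are never used up. Let $\iota$ be the operator which turns an output $z$ into the input $v\mapsto\partial_vz$, in all possible ways. Then
\[Q=b+uB+\iota+\hbar\Delta\]
is a differential and a derivation of $\star$. Indeed, it is the derivation extending $b+uB+\iota$ on linear elements, and $\hbar\Delta$ is the term produced by restoring the normal order.

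The part of $\cA$ with $k\geq1$, with the bracket $\hbar^{-1}[-,-]_\star$, is the Lie algebra $\widehat{\mathfrak h}$ of~\cite{CCT}, with $\hbar$ inverted. The string vertices of~\cite[Theorems A and B]{CCT} give an odd element
\[\gamma=\sum_{g,\,k\geq1,\,l}\widehat\beta_{g,k,l}\,\hbar^{g-1}\lambda^{2g-2+k+l},\qquad Q\gamma+\gamma\star\gamma=0 .\]
Each $\widehat\beta_{g,k,l}$ is a finite combination of graph operations decorated with powers of $u$. The coefficients are rational and independent of $A$.

\begin{lem}\label{flat}
If $A$ is admissible, there is an even element $E\in1+\lambda\cA$ with $QE=E\star\gamma$. The element $E_0$ is a cycle of $\cF$, and its class $Z$ is unique up to a scalar series.
\end{lem}

\begin{proof}
Filter $\cA$ by $k+l$. On the associated graded complex, first take homology with respect to $b+uB$. Then $\iota$ becomes the Koszul differential of the isomorphism between $H_*(L_-)$ and the continuous dual of $H_*(L_+)$. Hence the homology of $(\cA,Q)$ consists of scalars.

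The operator $x\mapsto Qx-(-1)^{|x|}x\star\gamma$ is a differential which agrees with $Q$ modulo $\lambda$. Since scalars are even, an induction on the power of $\lambda$ shows that $1$ extends to a cycle $E$, uniquely up to scalars and boundaries. Finally $x\mapsto x_0$ is a chain map from this complex to $\cF$, because $\iota x$ and $x\star\gamma$ have inputs.
\end{proof}

\begin{defn}
Use~\eqref{fock} to write $Z$, up to a scalar, as the exponential of $\sum F_{g,n}\hbar^{g-1}\lambda^{2g-2+n}$, with $F_{g,n}$ of polynomial degree $n\geq1$. For $a_1,\ldots,a_n\in\cH$ put
\[\langle a_1,\ldots,a_n\rangle^s_g=\partial_{ua_1}\cdots\partial_{ua_n}F_{g,n}.\]
The insertion $\alpha\psi^k$ stands for $u^ks(\alpha)$.
\end{defn}

These are the invariants of~\cite{CT}. There one chooses $\beta\in\cF$ such that $e^{\beta/\hbar}$ is a cycle and $\iota\beta/\hbar$ is gauge equivalent to $\gamma$, and one sets $Z=[e^{\beta/\hbar}]$. We have $Qe^{\beta/\hbar}=e^{\beta/\hbar}\star\iota\beta/\hbar$. If $U$ is the gauge transformation, then $U-1$ has inputs, so $E=e^{\beta/\hbar}\star U$ is a solution with $E_0=e^{\beta/\hbar}$.

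The invariants commute with base change. We use three further properties from~\cite{CT}.
\begin{itemize}
\item[(a)] For two splittings $s,s'$, the invariant $\langle a_1,\ldots,a_n\rangle_g^s$ is a sum over stable graphs of type $(g,n)$, weighted by the inverse order of the automorphism group. The vertices carry the invariants for $s'$, the legs carry the $a_j$, and the edges carry
\begin{equation}\label{edge}
\frac{C_{s'}-C_s}{u_1+u_2},\qquad C_s=\sum_\nu s(\alpha_\nu)(u_1)\otimes s(\alpha^\nu)(u_2).
\end{equation}
Here $\alpha_\nu,\alpha^\nu$ are dual bases of $H$. This is Wick's formula relating the two isomorphisms~\eqref{fock}, and it is valid over any base.
\item[(b)] The invariant $\langle\Omega,a,a'\rangle_0$ is the constant term of $(a,a')$.
\item[(c)] Multiplying the inner product by $c$ multiplies $\Omega$ by $c$ and $F_{g,n}$ by $c^{2-2g-n}$. If everything is $\mathbb Z$-graded, with $u$ of degree $-2$ and an inner product of degree zero, then $F_{g,n}$ has degree $6g-6+2n$.
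\end{itemize}

\subsection{Cyclic models}
The Mukai pairing, and hence admissibility, does not require a cyclic structure, and it is invariant under quasi-isomorphisms~\cite{She}. We need the even case of the unital Darboux theorem, together with the invariance of the theory under cyclic isomorphisms.

\begin{prop}[\cite{AT2}]\label{darboux}
Let $A$ be an admissible, minimal, strictly unital $A_\infty$-algebra of finite dimension over a field. Let $\Omega\in\cH$ satisfy $([1],\Omega)=0$, and suppose that the constant term of $(\m_2(x,y),\Omega)$ is a perfect pairing on $A$. Then $A$ is unitally isomorphic to a cyclic algebra with Calabi--Yau class $\Omega$. Any two such models have the same invariants.
\end{prop}

We use the existence statement over two further bases. One is $\C[[t]]$, with the minimality and perfectness assumptions imposed modulo $t$. The other is a graded polynomial ring, with all data homogeneous. The construction of~\cite{AT2} applies to both without change. It first represents $\Omega$ by a closed unital homotopy inner product, and then removes the higher terms of the latter by induction on their length. Each step is linear over the base, and divides only by integers and by the length zero term. Minimality serves only to make that term invertible.

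\section{Morphisms and twisting}\label{sec-twist}

In this section, $A$ is an admissible cyclic algebra over $R=\C[[t]]$. We show that the generic fiber of a twist of $A$ controls part of the partition function of $A$.

\subsection{Morphisms}
Let $A'$ be an admissible cyclic algebra over $\K$. Its Hochschild complex $L'$ is not completed. A {\sl morphism} $f:L'\to L[t^{-1}]$ is a $\K$-linear chain map which commutes with all graph operations. We write $\cF_\K$ for $\cF$ with $t$ inverted in each coefficient of $\lambda$.

\begin{prop}\label{natural}
Given a morphism $f$, there is a map $H_*(\cF')\to H_*(\cF_\K)$, linear over $\K[\hbar^{\pm1}][[\lambda]]$, which sends $Z'$ to $Z$ and intertwines $\widehat v$ with $\widehat{fv}$ for every cycle $v\in L'((u))$.
\end{prop}

\begin{proof}
Define $\mathcal N$ in the same way as $\cA$, but with inputs in $L'$ and outputs in $L[t^{-1}]$. Since $f$ preserves $B$ and the Mukai pairing, the formulas for $Q$ and $\star$ make $\mathcal N$ a right differential graded module over $\cA'$. Restricting inputs along $f$ gives a chain map $\rho:\cA\to\mathcal N$. As $f$ commutes with graph operations, we have $\rho(x\star\gamma)=\rho(x)\star\gamma'$. It follows that
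\[Y=\rho(E)\star(E')^{-1}\]
satisfies $QY=0$.

Any $y\in\mathcal N$ defines an operator $\overline y:\cF'\to\cF_\K$ by $\overline y(z)=(y\star z)_0$, and $y\mapsto\overline y$ is a chain map. So $\overline Y$ is a chain map, and
\[\overline Y(E'_0)=(Y\star E')_0=E_0 .\]

For $w\in L'_+$, let $h_w$ be the operator on $\mathcal N$ which inserts $w$ into an input. If $v$ is a cycle, then $(b+uB)v_+=-\Theta v_-$, and therefore
\[Qh_{v_+}+h_{v_+}Q=\partial_{fv_+}-h_{\Theta v_-}.\]
On the other hand, $\overline Y$ fails to commute with $\partial_{v_+}$ only through the outputs of $Y$. It fails to commute with multiplication by $v_-$ only through the inputs of $Y$. Thus
\[\widehat{fv}\circ\overline Y-\overline Y\circ\widehat v=\hbar\,\overline{\partial_{fv_+}Y-h_{\Theta v_-}Y}=\hbar\,\overline{Q(h_{v_+}Y)},\]
which is null-homotopic.
\end{proof}

\subsection{Weak Maurer--Cartan elements}
An odd element $\xi\in tA$ is a {\sl weak Maurer--Cartan element} of curvature $w\in R$ if $\sum_k\m_k(\xi,\ldots,\xi)=w\cdot1$. Inserting any number of copies of $\xi$ before, between and after the arguments of the $\m_k$ defines new operations $\m_k^\xi$, for $k\geq1$. By strict unitality these form an uncurved cyclic algebra $A^\xi$, with the same inner product. Put
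\[j_\xi\big(a_0[a_1|\cdots|a_m]\big)=\sum_{i_0,\ldots,i_m\geq0}a_0[\xi^{i_0}|a_1|\xi^{i_1}|\cdots|a_m|\xi^{i_m}].\]
The sum converges in $L$.

\begin{lem}\label{twist}
The map $j_\xi$ commutes with $b$, with $\tr$ and with all graph operations.
\end{lem}

\begin{proof}
In $b\circ j_\xi$, the products involving only copies of $\xi$ insert a multiple of $1$ between bars, and so vanish in the normalized complex. The remaining terms give $j_\xi\circ b$. The map $j_\xi$ does not change the length zero component, so it preserves $\tr$.

Now fix a graph. Distributing the letters of $j_\xi(a)$ along a boundary cycle is the same as distributing the letters of $a$ and then inserting an arbitrary string of $\xi$'s into each resulting corner. There are no signs, since $\xi$ is even after the shift. At a black vertex these insertions replace $\m$ by $\m^\xi$. At a white vertex they apply $j_\xi$ to the output.
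\end{proof}

\begin{lem}\label{orth}
Let $\xi,\xi'$ have different curvatures. If $a$ and $a'$ are negative cyclic cycles of $A^\xi\otimes\K$ and $A^{\xi'}\otimes\K$, then $(j_\xi a,j_{\xi'}a')=0$.
\end{lem}

\begin{proof}
View $M=A\otimes\K$ as a bimodule, twisted by $\xi$ on the left and by $\xi'$ on the right. The square of its differential $\delta$ is a nonzero scalar, namely the difference of the curvatures up to sign. Then $\mathcal D=(\End(M),[\delta,-])$ is an acyclic differential graded algebra. The other bimodule operations form a strictly unital twisting cochain $\tau$, from the tensor product of the two bar constructions to $\mathcal D$. Summing over the insertions of $\xi$ and $\xi'$ in the Mukai graph gives
\begin{equation}\label{mukai}
\langle j_\xi a,j_{\xi'}a'\rangle=\sum\pm\,\str\big(\tau(\mathbf a_1;\mathbf a_1')\,\tau(\mathbf a_2;\mathbf a_2')\big).
\end{equation}
The sum is over the ways of cutting each cyclic word into two arcs, with $a_0$ in $\mathbf a_1$ and $a_0'$ in $\mathbf a_2'$.

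The right side of~\eqref{mukai} is defined for a strictly unital twisting cochain with values in any differential graded algebra with a trace. It is a chain map, by the twisting cochain equation and the trace property. Moreover $B$ is self-adjoint for it, since $\langle Ba,a'\rangle$ and $\pm\langle a,Ba'\rangle$ both equal the trace of $\tau$ summed over all rotations of both words.

By induction on length, strictly unital twisting cochains lift along any surjection with acyclic kernel. The subalgebra spanned by $1$ and $\delta$ is acyclic, so there is such a cochain $\tau_0$ with values in it. The supertrace vanishes on this subalgebra, because $\delta$ is an odd automorphism of $M$. Next lift $(\tau_0,\tau)$ along $\mathcal D\otimes\Omega^*_{[0,1]}\to\mathcal D\times\mathcal D$, where $\Omega^*_{[0,1]}$ denotes polynomial forms. For this lift, the higher residue pairing of $a$ and $a'$ is a closed form on $[0,1]$. Its value is zero at one end and $(j_\xi a,j_{\xi'}a')$ at the other.
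\end{proof}

\section{Matrix factorizations}\label{sec-mf}

In this section, we prove a stationary phase formula for the invariants of $\MF(W)$. We keep $R=\C[[t]]$, and put $P=R[[y_1,\ldots,y_N]]$.

\subsection{Givental's formula}
Let $\mu$ be the Milnor number of $W$. A {\sl Morsification} is an element $W_t\in P$ with $W_0=W$ which has $\mu$ distinct critical points $p_i\in tR^N$, with distinct critical values $w_i$. A generic arc in the universal unfolding gives one after a ramified base change. Replacing $t$ by $t^2$ if necessary, we may assume that $W_t=w_i+\frac12\sum z_a^2$ in suitable formal coordinates over $\K$ at each $p_i$.

The Brieskorn lattice
\[\cB=H^N\big(\Omega^*_{P/R}[[u]],\,ud-dW_t\big)\]
is free of rank $\mu$ over $R[[u]]$. The analogous lattice at $p_i$ is free over $\K[[u]]$ on the class $e_i$ of $dz_1\cdots dz_N$. Restriction gives an isomorphism
\[\cB\otimes_{R[[u]]}\K[[u]]\cong\bigoplus_i\K[[u]]\,e_i ,\]
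as one checks modulo $u$. The $i$-th component of $a\in\cB$ is the formal Gaussian integral
\[a^{(i)}(u)=(2\pi u)^{-N/2}\int e^{-(W_t-w_i)/u}\,a\]
at $p_i$. Saito's higher residue pairing is $\sum_ia^{(i)}(u)\,a'^{(i)}(-u)$. We call $\Omega\in\cB$ a {\sl volume class} if modulo $u$ it is represented by a form which does not vanish at the origin.

For $\varphi=\sum\varphi_ku^k$ with $\varphi_0\neq0$, and power series $a_j(u)$, put $T(u)=u(\varphi_0-\varphi(u))$ and
\[\KW_g(\varphi;a_1,\ldots,a_n)=\sum_{m\geq0}\frac{\varphi_0^{2-2g-n-m}}{m!}\int_{\Mbar_{g,n+m}}\prod_{j=1}^na_j(\psi_j)\prod_{j=n+1}^{n+m}T(\psi_j).\]
The definition and the dilaton equation give
\begin{equation}\label{dil}
\frac{d}{dc}\Big|_{c=0}\KW_g(\varphi+ch;a_1,\ldots,a_n)=-\KW_g(\varphi;a_1,\ldots,a_n,uh).
\end{equation}

Fix a volume class $\Omega$ and a splitting $s$ of $\cB$. Let $V=(V_g)$ be any collection of functions of the same type as $\KW$. Define $\Giv^V_g(a_1,\ldots,a_n)\in\K$ as the sum over stable graphs in (a), with each vertex labeled by a critical point. A vertex labeled $i$ carries $V(\Omega^{(i)};-)$ applied to $i$-th components. The edges carry~\eqref{edge}, where $s'$ is the splitting spanned by the $e_i$.

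Suppose that $W_t$ is an arc in the universal unfolding, $\Omega$ is a primitive form and $s$ is its flat splitting. Then $\Giv^{\KW}$ is Givental's formula for the ancestor invariants, in the graph form of~\cite{PPZ}. By~\cite[Theorem 1.1]{Mil} these invariants extend analytically over the whole unfolding. Their values at the origin are the {\sl Saito--Givental invariants}.

\subsection{The cyclic model}
For $p\in tR^N$, use difference quotients to write $W_t(y)-W_t(p)=\sum(y_a-p_a)q_a$. Let $X_p$ be the associated Koszul factorization. Its underlying module is independent of $p$, and so is its differential $\dd_p$ modulo $t$. Put $\cE_p=\End_P(X_p)$. At $t=0$, the object $X_0$ generates $\MF(W)$ and $\cE_0$ is smooth~\cite{Dyc}.

There is an explicit map of mixed complexes from the Hochschild complex of $\cE_p$ to $(\Omega^*_{P/R},-dW_t,d)$, see~\cite{Seg,PP,BW}:
\[\epsilon_p\big(a_0[a_1|\cdots|a_m]\big)=\sum_{i_0,\ldots,i_m}\pm\frac{\str\big(a_0(d\dd_p)^{i_0}da_1\cdots da_m(d\dd_p)^{i_m}\big)}{(m+i_0+\cdots+i_m)!}.\]
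It is obtained by inserting $\dd_p$ as in the definition of $j_\xi$, and then applying the supertrace and the Hochschild--Kostant--Rosenberg map. It is natural in $P$, and on homology it is invariant under isomorphisms of factorizations. At $t=0$ it is a quasi-isomorphism. Hence $\epsilon_0$ is a quasi-isomorphism on the completed complex.

The element $\dd_p-\dd_0\in t\cE_0$ is a weak Maurer--Cartan element of curvature $W_t(0)-W_t(p)$, and the twisted algebra is $\cE_p$. The formula shows that
\begin{equation}\label{compose}
\epsilon_0\circ j_{\dd_p-\dd_0}=\epsilon_p .
\end{equation}
Also $\epsilon_p(1)=0$. Indeed, a product of fewer than $2N$ Clifford generators has supertrace zero, while forms have degree at most $N$.

Consider first the function $\sum_{a=1}^{N/2}x_ax_a'$ over $\C$, which equals $\frac12\sum z_a^2$ in suitable linear coordinates. Give $x_a$ degree $0$ and $x_a'$ degree $-2$. The endomorphism algebra of its Koszul factorization then has a $\mathbb Z$-graded minimal model $\Cl$, a Clifford algebra. The class $[dz_1\cdots dz_N]$ has degree zero, so the Mukai pairing of its preimage under $\epsilon$ with itself is a nonzero constant. From now on we rescale $\epsilon$ by a constant depending only on $N$, so that this preimage $e$ satisfies $(e,e)=1$.

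Now return to $W_t$, and fix a volume class $\Omega\in\cB$. Homotopy transfer gives a strictly unital quasi-isomorphism $g:\cE_0\to A$, where $A$ is free of rank $2^N$ over $R$ and minimal modulo $t$. We use $g$ and $\epsilon_0$ to identify $\cH$ with $\cB$. Modulo $t$, the algebra $A$ is smooth and proper with even Hochschild homology, so $A$ is admissible. The class $[1]$ vanishes, and the pairing defined by $\Omega$ is perfect modulo $t$ by Kapustin--Li duality~\cite{Mur}. By Proposition~\ref{darboux} we may therefore assume that $A$ is cyclic, with Calabi--Yau class $\Omega$.

\subsection{Stationary phase}
For invertible $\varphi\in\K[[u]]$, choose a cyclic model of $\Cl\otimes\K$ with Calabi--Yau class $\varphi e$. Let
\[G_g(\varphi;a_1,\ldots,a_n)=\langle a_1e,\ldots,a_ne\rangle_g\]
be its invariants for the splitting spanned by $e$. They are independent of the model, by Proposition~\ref{darboux}.

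\begin{lem}\label{shape}
Write $a_j=\sum a_{j,l}u^l$. Then $G_g(\varphi;a_1,\ldots,a_n)$ is a linear combination, with constant complex coefficients, of the monomials
\begin{equation}\label{monomial}
\varphi_0^{2-2g-n-m}\,\varphi_{k_1}\cdots\varphi_{k_m}\,a_{1,l_1}\cdots a_{n,l_n},
\end{equation}
where $k_i\geq1$, $l_j\geq 0$ and $\sum k_i+\sum l_j=3g-3+n$. The same holds for $\KW$, and the two agree for $(g,n)=(0,3)$.
\end{lem}

\begin{proof}
By (c) we may assume $\varphi_0=1$. Choose a graded cyclic model over $\C[\varphi_1,\varphi_2,\ldots]$, with $\varphi_k$ of degree $2k$. Its invariants are homogeneous of the stated weight by (c), and they specialize to $G$. The claim for $\KW$ is a dimension count, and the last claim follows from (b).
\end{proof}

\begin{prop}\label{phase}
The identification $\cH\cong\cB$ takes the higher residue pairing to Saito's pairing. For every splitting $s$ over $R$, the invariants of $A$ are
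\[\langle a_1,\ldots,a_n\rangle_g^s=\Giv^G_g(a_1,\ldots,a_n).\]
In particular the right side lies in $R$.
\end{prop}

\begin{proof}
Let $\xi_i=\sum_kg_k(\dd_{p_i}-\dd_0,\ldots,\dd_{p_i}-\dd_0)$. These are weak Maurer--Cartan elements of $A$ with distinct curvatures. Twisting $g$ gives a map $\cE_{p_i}\to A^{\xi_i}$, which is a quasi-isomorphism because it is one modulo $t$. The induced maps on Hochschild chains commute with the maps $j$. Put $A_i=A^{\xi_i}\otimes\K$. By~\eqref{compose}, the map which $j_{\xi_i}$ induces from the negative cyclic homology of $A_i$ to $\bigoplus_k\K[[u]]e_k$ is given by $\epsilon_{p_i}$.

Its $k$-th component factors through the negative cyclic homology of $\End(X_{p_i}\otimes_P\K[[y-p_k]])$. For $k\neq i$ this algebra is acyclic, since one of the functions $y_a-p_{i,a}$ becomes a unit. For $k=i$ it is quasi-isomorphic to $\cE_{p_i}\otimes\K$, and by the Morse lemma it is the standard algebra considered above. Thus $A_i$ is a cyclic model of $\Cl\otimes\K$, and $j_{\xi_i}$ sends $e$ to $e_i$.

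By Lemmas~\ref{twist} and~\ref{orth}, the $e_i$ are orthonormal. This proves the first statement. Since $j_{\xi_i}$ preserves $\tr$, the Calabi--Yau class of $A_i$ is $\Omega^{(i)}e$.

Use the splitting $s'$ spanned by the $e_i$ to identify $H_*(\cF_\K)$ with series in the variables $u^{-k}e_i$. The partition function $Z_i=e^{F_i/\hbar}$ of $A_i$ is a series in the variables with index $i$. It is annihilated by the operators
\[\hbar\,\partial_v-\partial_vF_i,\qquad v\in u\K[[u]]e_i .\]
By Lemma~\ref{twist} and Proposition~\ref{natural}, these operators annihilate $Z$ as well. This holds for every $i$, so all derivatives of $Z/\prod_iZ_i$ vanish. Therefore
\[\langle a_1,\ldots,a_n\rangle^{s'}_g=\sum_iG_g\big(\Omega^{(i)};a_1^{(i)},\ldots,a_n^{(i)}\big).\]
Changing from $s'$ to $s$ by (a) completes the proof.
\end{proof}

\section{The contribution of a critical point}\label{sec-local}

In this section, we determine $G$ from the last sentence of Proposition~\ref{phase}. For $\varphi=1$ the result is Tu's theorem~\cite{Tu2}, up to Morita equivalence. We do not use that theorem.

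\begin{thm}\label{local}
We have $G=\KW$.
\end{thm}

\begin{proof}
We argue by induction on $D=3g-3+n$. The case $D=0$ is in Lemma~\ref{shape}. Fix $(g,n)$ with $D>0$, and let $\delta=G_g-\KW_g$. Every vertex of a stable graph with an edge has a smaller value of $D$. So for any Morsification,
\begin{equation}\label{difference}
\Giv^G_g(a_1,\ldots,a_n)-\Giv^{\KW}_g(a_1,\ldots,a_n)=\sum_i\delta\big(\Omega^{(i)};a_1^{(i)},\ldots,a_n^{(i)}\big).
\end{equation}

\medskip
\noindent{\bf Step 1: a family of relations.}
Let $r\geq4$ be even, and take
\[W_t=\frac{x^r}{r}-t^{r-1}x+\frac12\sum_{a=2}^Ny_a^2 .\]
We suppress the variables $y_a$ in the notation for forms. The critical points are $x=\tau$, with $\tau^{r-1}=t^{r-1}$. Let $I(f)\in\C[[u]]$ be the Gaussian integral of $f(x)\,dx$ at $x=1$, for $t=1$. By rescaling, the component of $x^k dx$ at $\tau$ is
\begin{equation}\label{scale}
\tau^{k-(r-2)/2}\,I(x^k)(u/\tau^r).
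\end{equation}

Let $s$ be the flat splitting of the primitive form $dx$. Keeping $s$ fixed, take
\[\Omega=\big(1+c_1x^{b_1}+\cdots+c_qx^{b_q}\big)dx,\qquad a_j=x^{d_j}dx,\]
with small $c_1,\ldots,c_q\in\C$. The coefficients in $t$ of each term of~\eqref{difference} are rational functions of the $c_l$, regular at $c=0$. Apply $\partial_{c_1}\cdots\partial_{c_q}$ at $c=0$.

The first term on the left has no pole in $t$, by Proposition~\ref{phase}. In the second term, by~\eqref{dil}, each derivative adds a leg carrying $-ux^{b_l}dx$. Here we use that a trivalent vertex of genus zero vanishes on a multiple of $u$. The result is an ancestor invariant of $(W_t,dx)$, so it has no pole by Milanov's theorem. Hence the derivative of the right side has no pole.

Define a linear form $v$ on polynomials in $n+q$ variables by
\begin{multline*}
v\big(x_1^{d_1}\cdots x_n^{d_n}\,z_1^{b_1}\cdots z_q^{b_q}\big)\\
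=\partial_{c_1}\cdots\partial_{c_q}\Big|_{c=0}\,\delta\Big(I\big(1+\textstyle\sum_l c_lx^{b_l}\big);I(x^{d_1}),\ldots,I(x^{d_n})\Big).
\end{multline*}
Let $\nu$ be the degree of the monomial. By~\eqref{scale} and Lemma~\ref{shape}, the derivative of the right side of~\eqref{difference} is this number multiplied by
\[\sum_\tau\tau^{\nu+(r-2)(g-1)-rD}.\]
If $\nu=D+g-1+j(r-1)$, the sum equals $(r-1)\,t^{(r-1)(j+g-1-D)}$. We conclude that, for any $q$,
\begin{equation}\label{relation}
v\text{ vanishes in degree }D+g-1+j(r-1)\quad\text{for }0\leq j\leq D-g.
\end{equation}

\medskip
\noindent{\bf Step 2: the case $(g,n)=(1,1)$.}
Here
\[\delta(\varphi;a)=\alpha\,\varphi_0^{-1}a_1+\beta\,\varphi_0^{-2}\varphi_1a_0\]
for some constants $\alpha,\beta$, where $a=\sum a_lu^l$. Write $I(x^k)=(r-1)^{-1/2}(1+\sigma_ku+\cdots)$. Apply~\eqref{relation} with $j=0$ to $x_1$ (for $q=0$) and to $z_1$ (for $q=1$). This gives
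\[\alpha\sigma_1+\beta\sigma_0=0,\qquad -\alpha\sigma_0+\beta(\sigma_1-2\sigma_0)=0.\]
The determinant is $(\sigma_1-\sigma_0)^2$, and $\sigma_1-\sigma_0=-\frac{r-2}{2(r-1)}\neq0$. So $\delta=0$.

\medskip
\noindent{\bf Step 3: the remaining cases.}
Now $D>g$, so we may take $j=1$. Choose $r$ so large that $\nu=D+g+r-2\geq2D$. Fix a monomial~\eqref{monomial}. We show that its coefficient in $\delta$ vanishes.

Take $q=m+M$, and let $\bar z$ be the average of $z_{m+1},\ldots,z_{m+M}$. The polynomial
\[\Phi=\bar z^{\,\nu-2D}\prod_{j=1}^n(x_j-\bar z)^{2l_j}\prod_{i=1}^m(z_i-\bar z)^{2k_i}\]
is homogeneous of degree $\nu$, so $v(\Phi)=0$. It vanishes to order $2D$ at $(1,\ldots,1)$. In the coordinates $X_j=x_j-1$ and $Z_i=z_i-1$, its leading form is
\[\Phi_0=\prod_j(X_j-\bar Z)^{2l_j}\prod_i(Z_i-\bar Z)^{2k_i}.\]

The series $I((x-1)^{2k-1})$ and $I((x-1)^{2k})$ are divisible by $u^k$. The coefficient of $u^k$ in the latter is $(2k-1)!!\,(r-1)^{-k-1/2}$. Since $\delta$ has weight $D$, only the monomials of $\Phi_0$ with all exponents even contribute to $v(\Phi)$.

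Consider such a monomial. The halves of its exponents in the $X_j$ select the factors $a_{j,l}$ of a term of $\delta$. The halves of its positive exponents in the $Z_i$, say $m'$ in number, select the factors $\varphi_k$. The other $q-m'$ derivatives fall on $\varphi_0^{-(\chi+m')}$, where $\chi=2g-2+n$, and produce the factor
\[(-1)^{q-m'}\frac{(\chi+q-1)!}{(\chi+m'-1)!}.\]
The powers of $(r-1)^{-1/2}$ combine to a constant independent of $M$. So after division by $(-1)^q(\chi+q-1)!$, the value of $v$ on each such monomial is bounded independently of $M$.

For $k\geq1$, the coefficients of the monomials of $\bar Z^{2k}$ with all exponents even add up to at most $(2k-1)!!\,M^{-k}$. Hence, as $M\to\infty$, only the term $\prod X_j^{2l_j}\prod Z_i^{2k_i}$ of $\Phi_0$ survives. Its contribution is a nonzero multiple of the coefficient of~\eqref{monomial} in $\delta$. That coefficient is therefore zero, and the induction is complete.
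\end{proof}

\section{The comparison and the product formula}\label{sec-end}

In this section, we remove the parity assumption and prove the theorems of the Introduction.

\subsection{An odd number of variables}
Tensoring with the Clifford algebra on one odd generator does not change the categorical enumerative invariants~\cite[Appendix B]{AT2}. It takes $\MF(W)$ to $\MF(W+\frac12z^2)$, up to Morita equivalence. The map $a\mapsto a\,dz$ identifies the Brieskorn lattices of $W_t$ and $W_t+\frac12z^2$, and it preserves all Gaussian components. For odd $N$, we use these two maps to identify the negative cyclic homology of $\MF(W)$ with the Brieskorn lattice of $W$. Both sides of the following theorem are then unchanged when $\frac12z^2$ is added.

\begin{thm}\label{general}
Let $W_t$ be a Morsification of $W$, let $\Omega\in\cB$ be a volume class and let $s$ be a splitting of $\cB$. For $a_1,\ldots,a_n\in\cB$, the series $\Giv_g^{\KW}(a_1,\ldots,a_n)$ has no pole at $t=0$. Its value there is the categorical enumerative invariant of $\MF(W)$ for the reductions of $\Omega$, $s$ and the $a_j$ modulo $t$.
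\end{thm}

\begin{proof}
We may assume that $N$ is even. By Proposition~\ref{phase} and Theorem~\ref{local}, the series is an invariant of the cyclic algebra $A$ over $\C[[t]]$. The invariants commute with reduction modulo $t$. Finally, $A/tA$ is a cyclic model of the endomorphism algebra of a generator of $\MF(W)$, with the required Calabi--Yau class.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{main}.}
Restrict the primitive form and its flat splitting to a generic arc through the origin of the universal unfolding, and apply Theorem~\ref{general}. \qed

\subsection{Cup products}
We are now ready to treat tensor products.

\medskip
\noindent{\bf Proof of Theorem~\ref{main2}.}
Choose the arcs so that the sum of the $p$ Morsifications has distinct critical values. Apply Theorem~\ref{general} to this sum, with the product of the primitive forms and the product of the flat splittings. Gaussian integrals multiply. Hence the graph sum is Givental's formula for the tensor product $R^1\otimes\cdots\otimes R^p$ of the $R$-matrices of the factors.

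For small $t\neq0$, the cup product $\prod_j\Lambda^j_t$ is a semisimple homogeneous cohomological field theory with flat unit. By Teleman's theorem~\cite{Tel} it is given by Givental's formula, for the unique $R$-matrix solving the differential equation defined by its Euler multiplication and its grading operator. Each of these two operators is the sum of the corresponding operators of the factors. So the solution is $R^1\otimes\cdots\otimes R^p$, which proves the formula.

For $W_j=-x_j^{r_j}$ with the stated primitive form, the Frobenius manifold is that of $r_j$-spin theory. Then $\Lambda_t^j$ is the shifted Witten class, which specializes to Witten's class at $t=0$, see~\cite{PPZ}. \qed

\end{document}
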